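# Stratifications and wall-crossing for quasi-maps from anchored curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a reductive group $G$ act on an affine scheme $X$. We construct a stack of maps from twisted curves to $X/G$, lying over all of $\overline{\mathcal M}_{g,n}$, on which every stability parameter defines a $\Theta$-stratification. Each semistable locus has a good moduli space that is proper over the affine quotient. The quasi-map spaces of all GIT chambers occur among these loci, up to a modification that preserves virtual classes. We deduce a wall-crossing formula for $K$-theoretic quasi-map invariants under variation of GIT, in every genus.

**Contents.** 1. Introduction. 2. Gieseker maps. 3. Stratifications. 4. Quasi-maps.

## 1 Introduction

Let $G$ be a reductive group acting on an affine scheme $X$, and let $\theta$ be a character such that $X^{\theta\text{-ss}}$ has finite stabilizers. Stable quasi-maps [CKM, CCK] compactify the space of maps from smooth curves to $X^{\theta\text{-ss}}/G$. The effect of rescaling $\theta$ is well understood [Zh]. Moving $\theta$ to another GIT chamber is harder. The two spaces allow different rational bridges, and on the wall between them the stabilizers have positive dimension.

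Halpern-Leistner, Fernandez Herrero, Inchiostro and Stephens describe what a solution should look like in the introduction to [HFIS]. They ask for one large stack of maps to $X/G$, with a $\Theta$-stratification for each stability parameter, whose semistable loci have proper good moduli spaces and include the quasi-map spaces. They propose to build it over their stack of *anchored curves*. These are semistable curves with a line bundle that is ample over the stabilization, and a cosection trivializing it generically on the stable components. They announce the case $X/G=B\mathrm{SL}_N$.

This paper carries out that proposal for all $X$ and $G$. Embed $G$ in a product $G'$ of general linear groups, so that a multiple of every character extends to $G'$. Replacing $X$ by the affine scheme $G'\times^GX$, we may assume
$$G=\textstyle\prod_i\mathrm{GL}_{N_i},\qquad N:=\sum_iN_i.$$
We fix a closed equivariant embedding of $X$ in a representation $V$. A $G$-bundle is now a graded vector bundle $E=\bigoplus E_i$, with associated bundles $V(E)$ and $E(\theta)$. A map to $X/G$ is a pair $(E,u)$, where $u$ is a section of $V(E)$ with values in $X$.

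**Definition 1.0.1** (Gieseker maps). Fix an integer $m\ge1$. The stack $\mathscr M$ parameterizes the following data, which are made precise in Section 2:

1. a point of a smooth stack $\mathscr A$ of anchored curves $C$, obtained from stable curves by inserting rational chains of length bounded in terms of $m$;
2. a twisted curve $\pi:\widetilde C\to C$, obtained by inserting a second chain at each node;
3. a map $(E,u):\widetilde C\to X/G$ such that $E$ is a Gieseker bundle.

Being Gieseker is an open condition on the restriction of $E$ to the chains in (2). Thus $\mathscr M$ contains every map from a smooth curve, and it has a quasi-smooth derived structure when $X$ is smooth.

The curve $C$ carries a canonical ample bundle $\mathcal H$, and $\mathscr M$ carries a rational line bundle $\mathcal B$ supported on the boundary. A *stability parameter* is a pair $p=(\theta,\mathcal N)$ of a rational character and a rational line bundle on $\mathscr A$. It determines
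$$L_p:=\det R\Gamma(E)^{-1}\otimes\langle E(\theta),\mathcal H\rangle\otimes\mathcal N\otimes\mathcal B^{\epsilon},$$
where $\langle-,-\rangle$ is the Deligne pairing and $\epsilon$ is a positive infinitesimal.

**Theorem 1.0.2.** *For every $p$, the stack $\mathscr M$ has a well-ordered $\Theta$-stratification whose open stratum is the $L_p$-semistable locus $\mathscr M^{\rm ss}(p)$. This locus is of finite type, and it has a good moduli space that is proper over $X/\!\!/G:=\operatorname{Spec}k[X]^G$.*

There is no hypothesis on stabilizers, so $\theta$ may lie on a wall.

Call an integral character $\theta$ *admissible* if $X^{\theta\text{-ss}}$ has finite stabilizers and $\theta$ is sufficiently divisible, in the sense fixed in Section 4. Let $Q_d(\theta)$ be the stack of $0^+$-stable quasi-maps of genus $g$ with $n$ untwisted markings and $\deg E(\theta)=d$.

**Theorem 1.0.3.** *There is an explicit $\mathcal N_0$ with the following property. Let $\theta$ be admissible, let $d<m$, and let $\delta\gg0$. The degree $d$ part $Q'_d(\theta)$ of $\mathscr M^{\rm ss}(\delta\theta,\mathcal N_0^\delta)$ has a morphism*
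$$\kappa:Q'_d(\theta)\to Q_d(\theta)$$
*which is the base change of a proper birational morphism of Deligne–Mumford type between smooth stacks of curves. If $X$ is smooth, then $R\kappa_*\mathcal O^{\rm vir}=\mathcal O^{\rm vir}$ and $\kappa_*[Q'_d(\theta)]^{\rm vir}=[Q_d(\theta)]^{\rm vir}$.*

There are finitely many GIT chambers. So once the degrees of the $E_i$ are fixed, a single $m$ works for all chambers at once.

**Theorem 1.0.4** (Wall-crossing). *Suppose that $X$ is smooth and $k[X]^G=k$. Fix the degrees of the $E_i$, let $Q_\pm$ be the quasi-map spaces of two admissible characters, and take $m\gg0$. Let $\mathcal F$ be a perfect complex on $\mathscr M$ whose restrictions to $Q'_\pm$ are pulled back from complexes $\mathcal F_\pm$ on $Q_\pm$.*

*The segment joining the two stability parameters meets finitely many walls. The semistable locus on the $i$-th wall has two finite $\Theta$-stratifications, whose open strata are the semistable loci on the two sides. If $\mathcal Z_i^\pm$ are the sets of centers of their unstable strata, then*
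$$\chi^{\rm vir}(Q_+,\mathcal F_+)-\chi^{\rm vir}(Q_-,\mathcal F_-)=\sum_i\Big(\sum_{Z\in\mathcal Z_i^-}-\sum_{Z\in\mathcal Z_i^+}\Big)\chi^{\rm vir}\big(Z,\mathcal F\otimes e(N_Z)^{-1}\big).$$

The inverse Euler class $e(N_Z)^{-1}$ is recalled in Section 4.4. One may take for $\mathcal F$ any tensor product of evaluation classes, cotangent lines, classes from $\overline{\mathcal M}_{g,n}$, index complexes and their determinants.

The stratification is built in two steps. We first hold the anchored curve fixed and obtain a moduli space that is proper over $\mathscr A$. We then let the anchored curve degenerate. For large $\theta$, the second step becomes a Chow stability problem for the zeros of a semi-invariant. Its solution moves these zeros off the nodes and markings, which produces quasi-maps.

For a fixed smooth curve, the stratification is due to Halpern-Leistner and Fernandez Herrero [HF1], and our first step adapts their infinite dimensional GIT. Wall-crossing with a fixed parameterized component was studied in [GW]. Over $\overline{\mathcal M}_{g,n}$, the targets $B\mathbb G_m$ and $B\mathrm{GL}_N$ are treated in [FTT, HF2]. See also [DI] on limits of maps to stacks and [St] on strictly semistable quasi-maps. Bundles on chains go back to [Gi, Ka], and their description by fans on twisted chains to [MT, So]. The stack $\mathscr A$ is a symmetric variant of Li's expansions [Li], and the weight computation in Section 4.2 is modeled on [GHH].

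The quasi-map spaces appear through the modification $\kappa$, not as open substacks of $\mathscr M$. We do not treat twisted markings or projectivity.

### Notation and conventions

The field $k$ is algebraically closed of characteristic $0$, the scheme $X$ is of finite type, and $2g-2+n>0$. We write $\Theta=\mathbb A^1/\mathbb G_m$. A *filtration* of a point $z$ is a map $f$ from $\Theta$ with $f(1)=z$, and $f(0)$ is its *limit*. We allow filtrations to be rescaled by positive rational numbers.

We set $\operatorname{wt}(L,f)=c$ if $f^*L\cong\mathcal O(-c\cdot0)$. A point is *semistable* if all its filtrations have weight $\le0$. Weights and degrees of $L_p$ lie in $\mathbb Q_\epsilon:=\mathbb Q\oplus\mathbb Q\epsilon$, ordered lexicographically, and $\operatorname{wt}_0$ denotes the first component. Theorem 1.0.2 is proved for parameters with coefficients in $\mathbb Q_\epsilon$, and walls may occur at such parameters.

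## 2 Gieseker maps

In this section we construct $\mathscr M$. The main result is Proposition 2.3.1, which compares Gieseker bundles with torsion-free sheaves.

### 2.1 Symmetric expansions

Suppose that a family of curves has a node with étale local equation $xy=(h_1\cdots h_l)^2$, where the $h_j$ are non-zero-divisors on the base. Blow up the product of the ideals $(x,y,h_1\cdots h_j)$ for $1\le j\le l$. The result is covered by the charts
$$x'y'=h_j,\qquad x'=x/(h_1\cdots h_{j-1}),\qquad y'=h_1\cdots h_j/x,$$
and their mirror images. The node is thus replaced by a chain whose nodes have smoothing parameters $h_1,\dots,h_l,h_l,\dots,h_1$, with units omitted. We call this the *expansion along* $(h_1,\dots,h_l)$. It is independent of the coordinates, because $(x,y)$ is the ideal of the relative singular locus.

At a marking $x=0$ we blow up the ideals $(x,h_1\cdots h_j)$ instead. This gives a tail carrying the marking on its last component.

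**Definition 2.1.1.** Étale locally on $\overline{\mathcal M}_{g,n}$, each node has a smoothing parameter, which is a map to $\Theta$. For each node, form the fiber product with
$$\Theta^{m+1}\to\Theta,\qquad(t_0,\dots,t_m)\mapsto(t_0\cdots t_m)^{4r}.$$
The integer $r$ is fixed in Section 2.2. For each marking, take the product with $\Theta^m$, with coordinates $t_1,\dots,t_m$. The displayed map is an isomorphism over the open point, so these stacks glue to a stack $\mathscr A$.

Let $C\to\mathscr A$ be the expansion of the stable curve along $(t_m^{2r},\dots,t_0^{2r})$ at each node, and along $(t_m^{2r},\dots,t_1^{2r})$ at each marking. A node with parameter $t_j^{2r}$ has *index* $j$.

Put $\tau_j=(t_j\cdots t_m)^{2r}$. The ideals blown up are $I_j=(x,y,\tau_j)$ at a node and $I_j=(x,\tau_j)$ at a marking. Their product generates an invertible ideal $\mathcal I\subset\mathcal O_C$, which makes $C$ an anchored curve of degree $0$. The bundle $\mathcal H:=\mathcal I\otimes(\omega^{\log})^{4(m+1)}$ is relatively ample.

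The stack $\mathscr A$ is smooth and of finite type, with affine diagonal. Over an affine étale chart of $\overline{\mathcal M}_{g,n}$ it is the quotient of an affine scheme by a diagonalizable group, and the invariants are the functions on the chart. So its good moduli space is $\overline M_{g,n}$. In particular it is universally closed, $\Theta$-complete and $S$-complete [AHH]. The sum of the squares of the weights of all the $t_j$ defines a norm on its graded points.

**Definition 2.1.2.** Each node of $C$ has equation $xy=t^{2r}$, where $t$ is one of the $t_j$. Let $\mathscr E\to\mathscr A$ be obtained, as above, by adjoining a factorization $t=s_0\cdots s_N$ for each node of $C$. Expand $C$ along $(s_0^r,\dots,s_N^r)$, and replace each resulting node by the twisted node $\{\xi\eta=s_j\}/\mu_r$. This defines $\pi:\widetilde C\to C$ over $\mathscr E$.

The morphism $\mathscr E\to\mathscr A$ is flat and lci. By the *generic locus* of a stack over $\mathscr A$ we mean the locus where $C$ is smooth.

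### 2.2 Gieseker bundles

Identify the cocharacters of the diagonal torus with $\mathbb Z^N$. Let $W$ be the Weyl group and let $\widetilde W=\mathbb Z^N\rtimes W$. Choose a finite set $\Phi$ of non-zero characters that contains the coordinates, the roots and the non-zero weights of $V$, and that is stable under $W$ and under sign changes of the coordinates.

The hyperplanes $w(a)\in\mathbb Z$, for $w\in\Phi$, cut $\mathbb R^N$ into polytopes. Let $\Sigma$ be the barycentric subdivision. The *label* of a vertex is the dimension of the cell of which it is the barycenter. A maximal simplex has one vertex $a_j$ of each label $j=0,\dots,N$, and labels are preserved by $\widetilde W$ and by $-1$. Fix $r$ such that all vertices lie in $\frac1r\mathbb Z^N$.

**Lemma 2.2.1.** *There is a function $\psi$ on $\mathbb R^N$, rational affine on each simplex and invariant under $\widetilde W$ and $-1$, whose restriction to $[0,1]^N$ is concave with the maximal simplices as its domains of linearity.*

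*Proof.* Let $\operatorname{sq}$ be the piecewise linear interpolation of $x^2$ at the integers. By the sign symmetry, $\sum_{w\in\Phi}w(a)^2=\sum_ic_i(a^i)^2$, where the $a^i$ are the coordinates of $a$. Hence
$$\textstyle\sum_ic_i\operatorname{sq}(a^i)-\sum_{w\in\Phi}\operatorname{sq}(w(a))$$
is invariant. On the cube it is concave, and its domains of linearity are the cells of the arrangement. Raise its value at each vertex of label $j$ by $\eta^{N+1-j}$, for a small rational $\eta>0$. This performs the stellar subdivisions of the cells in order of decreasing dimension. ∎

Work near a node $xy=t^{2r}$ of $C$. Over $s_j=0$, the two nodes with parameter $s_j$ cut $\widetilde C$ into three divisors $A_j^-,A_j^0,A_j^+$. We order them so that $\operatorname{div}(x)=r\sum_j(A_j^0+2A_j^+)$. For $b\in(\frac1r\mathbb Z)^{N+1}$, put
$$\mathcal O(b):=\mathcal O\big(-r\textstyle\sum_jb_j(A_j^0+2A_j^+)\big).$$
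Adding the same integer to all $b_j$ does not change this bundle up to isomorphism. Exchanging $x$ and $y$ replaces $b$ by $-b$.

**Lemma 2.2.2.** *Suppose that all $b_j$ lie in one interval $[l,l+1]$ with $l\in\mathbb Z$.*

1. *$R\pi_*\mathcal O(b)$ is a sheaf, flat over the base with torsion-free fibers, and its formation commutes with base change. If $l=0$, it is the ideal $(x,P_b)$, where $P_b=\prod_js_j^{2rb_j}$.*
2. *Consider a fiber on which $J=\{j:s_j=0\}$ is non-empty, and let $j_0=\min J$. Then $\mathcal O(b)$ has total degree $0$ on the chain. If a section defined near the chain is non-zero at the end node on the branch $x\ne0$, then $b_{j_0}$ is an integer and $b_{j_0}=\max_Jb_j$. If it is non-zero at the other end, then $b_{j_0}=\min_Jb_j$.*

*Proof.* We may assume that $l=0$ and that the base is $\mathbb A^{N+1}$, so that everything is toric. The fan is supported on the cone $0\le z\le2r\sum\ell_j$, where $z=\operatorname{ord}x$ and $\ell_j=\operatorname{ord}s_j\ge0$. The support function $\gamma$ of $\mathcal O(b)$ has slopes $b_0,\dots,b_N,b_N,\dots,b_0$ in the variable $z$.

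The higher cohomology in the degree of a monomial $x^is^e$ is the reduced cohomology of the set where $iz+e\cdot\ell<\gamma$ [CLS, §9.1]. The function $iz+e\cdot\ell-\gamma$ is monotone in $z$, since the numbers $i-b_j$ do not change sign. So this set retracts onto its intersection with one of the faces $z=0$ and $z=2r\sum\ell_j$. That intersection is convex or empty, so the higher cohomology vanishes.

The sections form the free module over the base with basis $x^i$ for $i\ge1$ and $P_by^i$ for $i\ge0$. Comparing leading terms shows that $x+y$ acts injectively on each fiber. This proves (1).

The degrees on the components of the chain are the successive differences of the slopes, so they sum to $0$. At the first end node we have $x=\xi^r$ up to a unit, and $\mathcal O(b)$ is generated by $\xi^{rb_{j_0}}$. So the section $x$ is non-zero there only if $b_{j_0}=1$, and $P_b$ is non-zero there only if $b_j=0$ for all $j\in J$. The other end is symmetric. ∎

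For a maximal simplex $\sigma$ with vertices $a_0,\dots,a_N$, let $E_\sigma:=\bigoplus_{i=1}^N\mathcal O(a_0^i,\dots,a_N^i)$. Its isomorphism class depends only on the $\widetilde W$-orbit of $\sigma$. By the choice of $\Phi$, Lemma 2.2.2 applies to every summand of $E_\sigma$, of $V(E_\sigma)$, and of the bundle of graded endomorphisms of $E_\sigma$.

**Definition 2.2.3.** A $G$-bundle on a geometric fiber of $\widetilde C$ is *Gieseker* if, étale locally on $C$ near each node, it is isomorphic to some $E_\sigma$. We write $\mathscr G\to\mathscr E$ for the stack of fiberwise Gieseker bundles.

**Lemma 2.2.4.** *The Gieseker condition is open, and a family of Gieseker bundles is isomorphic to some $E_\sigma$ étale locally on $C$ near each node.*

*Proof.* Suppose that $E\cong E_\sigma$ near a node in one fiber. On that fiber $R^1\pi_*\mathcal Hom(E_\sigma,E)=0$, where homomorphisms are graded. By cohomology and base change, the isomorphism lifts to a homomorphism over an étale neighborhood of the node. Since $\pi$ is proper, it is an isomorphism over a smaller neighborhood. ∎

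Thus $\mathscr G$ is smooth over $\mathscr E$, with affine diagonal. The forgetful morphism $\mathscr M\to\mathscr G$ is affine and of finite type. Define
$$\mathcal B:=\mathcal O\Big(-\sum_{\text{nodes of }C}\ \sum_j2r\,\psi(a_j)\operatorname{div}(s_j)\Big).$$
This makes sense because, along $s_j=0$, the monodromy of $E$ determines $a_j$ up to $\widetilde W$ and sign.

**Lemma 2.2.5.** *Let $E$ be a Gieseker bundle over an integral base, and let $u$ be a lift to $\mathscr M$ over a dense open subset of the base. If $u$ is regular at the generic points of all fibers of $C$, then the lift extends over the whole base.*

*Proof.* The sheaf $\pi_*V(E)$ is flat with torsion-free fibers. So it has depth at least $2$ at every point that is neither generic in its fiber nor in the generic fiber. Hence $u$ extends to a section of $V(E)$. It takes values in $X$ by density. ∎

### 2.3 Comparison with torsion-free sheaves

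Let $\mathscr T\to\mathscr A$ be the stack of graded torsion-free sheaves $F=\bigoplus F_i$ on $C$, with $F_i$ of rank $N_i$ on every component.

**Proposition 2.3.1.** *The morphism $\mathscr G\to\mathscr T$, $E\mapsto\pi_*E$, is proper with finite relative inertia. The bundle $\mathcal B$ has positive degree on every curve in a fiber.*

*Proof.* The generic locus is dense in $\mathscr G$, and the morphism is an isomorphism there.

**Step 1.** We show that the relative diagonal, which is affine, is proper. By density, it suffices to treat two points $E,E'$ of $\mathscr G$ over a complete DVR with algebraically closed residue field and uniformizer $\varpi$, with smooth generic fiber and the same image $F$ in $\mathscr T$.

Near a node $xy=\varpi^\ell$, Lemma 2.2.2 gives
$$F\cong\bigoplus_i(x,\varpi^{\ell a^i}),\qquad a=\sum_j\frac{\operatorname{ord}s_j}{\operatorname{ord}t}\,a_j\in\sigma.$$
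The module $(x,\varpi^e)$ determines $e$ modulo $\ell$. By Krull–Schmidt, $F$ therefore determines $a$ modulo $\widetilde W$. So it determines the labeled barycentric coordinates of $a$, and hence each $\operatorname{ord}s_j$. The two points of $\mathscr E$ thus agree.

On the common curve $\widetilde C$, the bundle $E_\sigma$ depends only on the smallest face containing $a$. So $E$ and $E'$ are locally isomorphic to the same $E_\sigma$, and $\pi_*\mathcal Hom(E,E')$ has depth $2$ at the node. The given isomorphism away from the node therefore extends, and so does its inverse.

**Step 2.** By [Fa, Thm. 3.5] and Artin approximation, $\mathscr T$ has a smooth cover by affine schemes $Z$ with the following property. Étale locally near each node, $F$ is the cokernel of $\left(\begin{smallmatrix}y&P\\-Q&-x\end{smallmatrix}\right)$, for block diagonal $N\times N$ matrices over $\mathcal O(Z)$ with $PQ=QP=t^{2r}$. Wherever $t$ is a non-zero-divisor, $F$ is the image of $(x,P):\mathcal O^{2N}\to\mathcal O^N$. Row and column operations on $P$ do not change its isomorphism class.

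We treat one node; for several, take the main component of the fiber product of the modifications below and normalize. Let $Z_1$ be the normalized blow-up of the closure of the generic locus of $Z$ along the ideals of minors, of all sizes, of the blocks of $P$. Locally on $Z_1$, the matrix $P$ is equivalent to $\operatorname{diag}(p_i)$, where $p_i\mid p_{i+1}$ within each block and $p_i\mid t^{2r}$. The divisors $\operatorname{div}(p_i)$ are globally defined.

Let $\sigma$ run over the maximal simplices in the part of the cube where the coordinates increase within each block. Write $\psi|_\sigma=c+\sum\mu_ia^i$, and put
$$D_\sigma=c\operatorname{div}(t^{2r})+\textstyle\sum_i\mu_i\operatorname{div}(p_i).$$
After scaling $\psi$, these divisors are Cartier. Symmetry and strict concavity of $\psi$ give $\mu_i>\mu_{i+1}$ within each block. Up to a trivial bundle, $\mathcal O(-D_\sigma)$ is therefore a product of positive powers of all the ideals that were blown up. So it is ample over $Z$.

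Let $Z_2$ be the normalized blow-up of the fractional ideal $\mathcal J=\sum_\sigma\mathcal O(-D_\sigma)$. It is finite over the projective bundle of $\bigoplus_\sigma\mathcal O(-D_\sigma)$, so $\mathcal J\mathcal O_{Z_2}$ is ample over $Z$.

**Step 3.** Cover $Z_2$ by small affine open sets $U$ on which $\mathcal J=\mathcal O(-D_\sigma)$ for some $\sigma$. Along each prime divisor of $U$, the vector of orders of $(p_1,\dots,p_N,t^{2r})$ lies in the cone over $\sigma$. So there are effective $\mathbb Q$-Cartier divisors $S_j$ with
$$\operatorname{div}(t)=\textstyle\sum_jS_j,\qquad\operatorname{div}(p_i)=2r\sum_ja_j^iS_j.$$
On a finite normal cover $U'\to U$ we can write $S_j=\operatorname{div}(s_j)$ and $t=\prod s_j$. Then $F\cong\pi_*E_\sigma$ near the node. Gluing $E_\sigma$ to $F$ gives a morphism $U'\to\mathscr G_Z$.

By Step 1, $\mathscr G_Z$ has a separated coarse space. Since $Z_2$ is normal, the morphisms just constructed descend to a morphism from $Z_2$ to this coarse space. It is proper and dominant, hence surjective. Therefore $\mathscr G_Z\to Z$ is proper. Finally $\sum_j2r\psi(a_j)S_j=D_\sigma$, so $\mathcal B$ pulls back to the relatively ample bundle $\mathcal J\mathcal O_{Z_2}$. ∎

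## 3 Stratifications

In this section we fix $p=(\theta,\mathcal N)$, write $L=L_p$, and prove Theorem 1.0.2.

### 3.1 Preliminaries

For a DVR $R$ with uniformizer $\varpi$, the test stacks are $\Theta_R=\operatorname{Spec}(R[t])/\mathbb G_m$ and $\overline{\rm ST}_R=\operatorname{Spec}(R[s,t]/(st-\varpi))/\mathbb G_m$. We also use $\Theta^2$. Each has the form $\mathcal Y=Y/T$, with $Y$ a regular surface and $T$ a torus. Let $\mathfrak o$ be the closed point and let $\mathcal Y^\circ$ be its complement.

A *modification* is a proper morphism $\mathcal W\to\mathcal Y$ with finite relative inertia, from a normal integral stack, that is an isomorphism over $\mathcal Y^\circ$. Its *exceptional curves* are the curves in the fiber over $\mathfrak o\in Y$. Invariant valuations are monomial, so these curves are rational and $T$ acts on them non-trivially. If there are none, then $\mathcal W=\mathcal Y$ by purity.

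**Theorem 3.1.1** ([HL1, Thm. B]). *Let $\mathscr Z\to\mathscr S$ be locally of finite type with affine diagonal, with $\mathscr S$ of finite type over $k$. Let $L$ be a $\mathbb Q_\epsilon$-line bundle, and let $\|\cdot\|$ be a rational quadratic norm on graded points relative to $\mathscr S$. Put $\mu=\operatorname{wt}/\|\cdot\|$, and assume the following relative to $\mathscr S$.*

- **(M)** *For $\mathcal Y=\Theta_R$ or $\overline{\rm ST}_R$, every map $\mathcal Y^\circ\to\mathscr Z$ extends to a modification on which $L$ has positive degree on each exceptional curve, and on which all fixed points over $\mathfrak o$ have the same norm.*
- **(B)** *For points in a bounded family, every filtration with $\mu>0$ can be replaced by one with $\mu$ at least as large whose limit lies in a fixed bounded family.*

*Then $\mu$ defines a $\Theta$-stratification relative to $\mathscr S$. If every $\mathscr Z_{\mu\le c}$ is quasi-compact, the semistable locus has a separated good moduli space relative to $\mathscr S$. It is proper over $\mathscr S$ if $\mathscr Z\to\mathscr S$ satisfies the existence part of the valuative criterion.*

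A filtration is *relative* if its image in $\mathscr S$ is trivial. This is an open and closed condition, so relative $\Theta$-strata are $\Theta$-strata. We use four standard facts.

**(F1)** Filtrations lift uniquely along proper morphisms with finite relative inertia.

**(F2)** Filtrations lift along good moduli space morphisms. Indeed, the base change to $\Theta$ has a unique closed point, which lies over $0$, and every point degenerates to it by a filtration [Ke, AHH].

**(F3)** In Theorem 3.1.1, a filtration of a semistable point has a semistable limit if and only if its weight is $0$ [AHH, Lem. 6.15].

**(F4)** A finite type stack with affine diagonal has a smooth representable cover by a torus quotient of an affine scheme to which all filtrations lift [HL1, Lem. 4.4.6]. On such a quotient, the filtrations of a point form a rational cone from a finite list. Hence, given finitely many line bundles, there is a finite set $\Pi$ with the following property: the vector of weights of any filtration of a point $z$ is a positive combination of weight vectors of filtrations of $z$ that lie in $\Pi$. Moreover, each weight is bounded by a constant times any given norm.

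### 3.2 Filling in codimension two

**Proposition 3.2.1.** *Let $\mathcal Y$ be $\Theta_R$, $\overline{\rm ST}_R$ or $\Theta^2$. Suppose given $\mathcal Y\to\mathscr A$ and a lift of $\mathcal Y^\circ$ to $\mathscr M$. The lift extends to a modification $\mathcal W$ on which $L$ has positive degree on each exceptional curve. Near the generic points of $C_{\mathfrak o}$, the bundle $E$ is pulled back from $\mathcal Y$.*

*Proof.* Extend $F=\pi_*E$ to an equivariant reflexive sheaf $\overline F$ on $C_Y$. Let $\Omega$ be the open subset of the relative smooth locus on which $\overline F$ is locally free. It contains the generic points of $C_{\mathfrak o}$, whose local rings are regular of dimension $2$. The section $u$ extends over $\Omega$ by Hartogs's theorem.

Write $\overline F^\vee$ as a quotient of a graded equivariant vector bundle $\mathcal P^\vee$. Then $\overline F\to\mathcal P$ is a subbundle on $\Omega$. Over $Y^\circ$ it is therefore injective on fibers, and its cokernel is flat. Let $W_1$ be the closure of the resulting section of $\operatorname{Quot}_{C_Y/Y}(\mathcal P)$. The universal subsheaf $F_1$ is flat with torsion-free fibers. It agrees with the pullback of $\overline F$ on $\Omega\times_YW_1$, because two flat quotients that agree over a dense open subset of an integral base coincide.

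Let $\mathcal W$ be the normalization of $(W_1/T)\times_{\mathscr T}\mathscr G$ in $\mathcal Y^\circ$. It is a modification by Proposition 2.3.1, and $u$ extends over it by Lemma 2.2.5.

For $l\gg0$, the bundle $\det R\Gamma(F_1\otimes\mathcal H^l)^{-1}$ is ample on the fiber of $W_1$ over $\mathfrak o$. Choose a divisor in $|\mathcal H^l|$ on $C_{\mathfrak o}$ that is contained in $\Omega$. Near this divisor, $F_1$ is constant over that fiber. So $\det R\Gamma(F_1)^{-1}$ is ample on the fiber, while $\langle E(\theta),\mathcal H\rangle$ and $\mathcal N$ have degree $0$ on exceptional curves. Thus $L$ is positive on the exceptional curves that are not contracted in $W_1$. On the others its degree is $\epsilon\deg\mathcal B>0$. ∎

**Corollary 3.2.2.** *Let $f_1,f_2$ be filtrations of a point of $\mathscr M$ whose images in $\mathscr A$ come from a map $\Theta^2\to\mathscr A$. They extend to a toric modification $\mathcal W\to\Theta^2$ mapping to $\mathscr M$. The weight $\omega(c)$ of the filtration given by $c\in\mathbb Q^2_{\ge0}$ is concave and piecewise linear, and it is linear only if $\mathcal W=\Theta^2$.*

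*Proof.* The two filtrations glue to a map from $\Theta^2\setminus\mathfrak o$. Apply Proposition 3.2.1, and note that $\omega$ is the support function of $L$. ∎

### 3.3 The stratification relative to $\mathscr A$

Fix a geometric point of $\mathscr M$, and let $F=\pi_*E$. For a component $v$ of $C$, let $\eta_v$ be its generic point and let $\alpha_v=\deg_v\mathcal H$. Let $E_v$ be the pullback of $E$ to the normalization of the corresponding component of $\widetilde C$.

By (F1) and Lemma 2.2.5, a relative filtration $\lambda$ is the same as a collection of graded weighted filtrations $\lambda_v$ of the spaces $F_{\eta_v}$ such that $u(\eta_v)\in V(F_{\eta_v})^{\ge0}$. These give a filtration of $F$ by saturated subsheaves $F^{\ge c}$. We use the norm $\|\lambda\|^2=\sum_v\alpha_v|\lambda_v|^2$. In the next formulas $\theta$ stands for its $\epsilon$-free part. The Rees construction gives
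$$\operatorname{wt}_0(\lambda)=\sum_cc\,\chi(\operatorname{gr}_cF)-\sum_v\alpha_v\,\theta(\lambda_v).\tag{1}$$
The sheaf $F$ has bounded colength in the direct image of $\bigoplus E_v$. Hence
$$\sum_cc\,\chi(\operatorname{gr}_cF)=\sum_v\sum_cc\deg(\operatorname{gr}_cE_v)+O(\|\lambda\|),\tag{2}$$
with a constant independent of the point and of $p$.

Let $\beta_v$ be the Harder–Narasimhan filtration of $E_v$, weighted by its slopes. Put $\mathsf b^2=\sum_v|\beta_v|^2/\alpha_v$.

**Lemma 3.3.1.** *The points with $\mathsf b\le c$ form a bounded family. Every point has a relative filtration of norm $\mathsf b$ with*
$$\operatorname{wt}_0\ge\mathsf b^2-\deg E(\theta)-K\mathsf b,$$
*where $K$ is independent of the point and of $p$.*

*Proof.* A bound on $\mathsf b$ bounds $\chi(F)$, and bounds from above the Euler characteristics of the subsheaves of $F$. So it bounds $F$, and $\mathscr M\to\mathscr T$ is of finite type.

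In characteristic $0$, the filtration of $V(E_v)$ induced by $\beta_v$ is its Harder–Narasimhan filtration. The section $u$ therefore lies in the part of non-negative slope. So $\lambda_v=\beta_v/\alpha_v$ is a relative filtration. By Lemma 2.2.2(2) we have $\sum_v\theta(\beta_v)=\deg E(\theta)$. Now apply (1) and (2). ∎

**Proposition 3.3.2.** *The function $\mu=\operatorname{wt}/\|\cdot\|$ defines a well-ordered $\Theta$-stratification of $\mathscr M$ relative to $\mathscr A$. Its semistable locus $\mathscr M^{\rm rel}$ is of finite type and has a relative good moduli space $\varphi:\mathscr M^{\rm rel}\to\mathscr R$, representable and proper over $\mathscr A\times X/\!\!/G$.*

*Proof.* We apply Theorem 3.1.1 over $\mathscr A\times X/\!\!/G$. Condition (M) follows from Proposition 3.2.1, since the norm is read off at the points $\eta_v$. As $|\deg E(\theta)|=O(\mathsf b)$, Lemma 3.3.1 shows that the loci $\mu\le c$ are bounded.

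To prove (B), consider a filtration with $\mu>0$ of a point in a bounded family. Let $F^1\subset\dots\subset F^l=F$ be its flag. The weight vectors $c_1\ge\dots\ge c_l$ on this flag that are compatible with $u$ form a cone cut out by weights of $V$. Only finitely many cones occur, and we fix generators for each. For a generator $\rho$, equation (1) reads
$$\operatorname{wt}_0(\rho)=\sum_{i<l}(\rho_i-\rho_{i+1})\chi(F^i)+O(1),$$
and the $\chi(F^i)$ are bounded above.

Let $c^*$ maximize $\operatorname{wt}_0(c)-\frac12\|c\|^2$ on the cone. It is rational and of bounded norm. If $c^*\ne0$, it spans the unique ray maximizing $\operatorname{wt}_0/\|\cdot\|$, and we replace the filtration by $c^*$. Each generator $\rho$ occurring in $c^*$ satisfies $\operatorname{wt}_0(\rho)=(c^*,\rho)$, which is bounded below. If $c^*=0$, we keep the filtration, and each generator occurring in it has $\operatorname{wt}_0(\rho)=0$.

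In both cases $\chi(F^i)$ is bounded below at every step where the weights jump. These subsheaves lie in finitely many Quot schemes, which proves (B). All these bounds are uniform for $\theta$ in a bounded set.

For the valuative criterion, take an $R$-point of $\mathscr A\times X/\!\!/G$ with a lift over the fraction field. By [BIS, Thm. 1.1], a map from the generic point of a DVR to $X/G$ that extends to $X/\!\!/G$ also extends over a root stack of the DVR. Apply this to the local rings of $C_R$ at the generic points of the special fiber. After adjoining a root of $\varpi$, we obtain lattices in $F$ at these points in which $u$ is regular. The reflexive extension of $F$ with these stalks is an $R$-point of $\mathscr T$. After extending $R$, it lifts to $\mathscr G$ by Proposition 2.3.1, and then to $\mathscr M$ by Lemma 2.2.5. ∎

### 3.4 Degenerating the anchored curve

Every relative graded point of $\mathscr M^{\rm rel}$ has weight $0$. So $L$ descends to a $\mathbb Q_\epsilon$-line bundle on $\mathscr R$ [Al, Thm. 10.3].

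**Lemma 3.4.1.** *Let $\mathbb G_m$ act non-trivially on $\mathbb P^1$, and let $\mathbb P^1/\mathbb G_m\to\mathscr R$ lie over a graded point of $\mathscr A$ supported at $a$. If the induced map $\mathbb P^1\to\mathscr R_a$ is non-constant, then $L$ has positive degree on $\mathbb P^1$.*

*Proof.* Let $z\in\mathscr M^{\rm rel}$ lie over the image of $1\in\mathbb P^1$. By (F2), the filtrations with limits $0$ and $\infty$ lift to filtrations $f_1,f_2$ of $z$. The degree is a positive multiple of $-\operatorname{wt}(f_1)-\operatorname{wt}(f_2)$.

The images of $f_1,f_2$ in $\mathscr A$ are given by opposite cocharacters. So they come from a map $\Theta^2\to B\mathbb G_m\to\mathscr A$ that kills the diagonal cocharacter. Apply Corollary 3.2.2. The filtration $(1,1)$ is relative, so
$$\operatorname{wt}(f_1)+\operatorname{wt}(f_2)\le\omega(1,1)\le0.$$
Suppose that both inequalities are equalities. Then $\mathcal W=\Theta^2$, and its closed point maps to $\mathscr M^{\rm rel}$ by (F3). We obtain a map $\mathbb A^2\to\mathscr R_a$ that is invariant under scaling, hence constant. Its image contains the orbit of $\varphi(z)$, which is a contradiction. ∎

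**Proposition 3.4.2.** *The bundle $L$ and the norm pulled back from $\mathscr A$ define a finite $\Theta$-stratification of $\mathscr R$. The locus $\mathscr R^{\rm ss}$ has a good moduli space that is proper over $X/\!\!/G$.*

*Proof.* Apply Theorem 3.1.1 over $X/\!\!/G$. The norm is positive definite because $\mathscr R\to\mathscr A$ is representable. Condition (B) is automatic, and the valuative criterion holds because $\mathscr A$ is universally closed.

Given $\mathcal Y^\circ\to\mathscr R$, the induced map to $\mathscr A\times X/\!\!/G$ extends to $\mathcal Y$. The normalized closure of the graph in the pullback of $\mathscr R$ is a modification. It satisfies (M) by Lemma 3.4.1. ∎

**Lemma 3.4.3.** *The preimage under $\varphi$ of each unstable stratum of $\mathscr R$ is a finite union of $\Theta$-strata.*

*Proof.* Remove the higher strata, and let $S$ be a connected component of the closed stratum, with center $Z$. Étale locally over $\overline{\mathcal M}_{g,n}$, we have $\mathscr R=M/H$, with $M$ a separated algebraic space and $H$ diagonalizable. Then $S=M^+/H$ and $Z=M^0/H$, where $M^0$ is open in the fixed locus of a cocharacter $\lambda$ and $M^+$ is its attractor. The map $M^+\to M^0$ is affine, with $\lambda$-invariants $\mathcal O_{M^0}$ [Dr].

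Let $Z'$ be the rigidification of $Z$ by the image of $\lambda$, given locally by $M^0/(H/\lambda(\mathbb G_m))$. Then $S\to Z'$ is a good moduli space morphism. Hence so is $\varphi^{-1}(S)\to Z'$.

The stack $\mathscr M$ has a norm on all of its graded points. Its square is the sum of the squared weights of all the parameters $s_j$, plus $\sum_v\deg_v(\omega^{\log})|\lambda_v|^2$ over the stable components. It is positive definite, since a cocharacter acting trivially on $\widetilde C$ has the same weights on all fibers of $E$.

Apply Theorem 3.1.1 to $\varphi^{-1}(S)\to Z'$, with $L$ and this norm. Condition (M) holds with $\mathcal W=\mathcal Y$. The relative filtrations of positive weight are exactly the lifts of positive multiples of the canonical filtrations on $S$. By (F2), every point has one, so $\varphi^{-1}(S)$ is a finite union of unstable strata. Since $S$ is open in the stack of filtrations of $\mathscr R$, these lifts form an open substack of the stack of filtrations of $\mathscr M^{\rm rel}$. So the strata are $\Theta$-strata in $\mathscr M^{\rm rel}$. ∎

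### 3.5 The proof of Theorem 1.0.2

**Lemma 3.5.1.** *Every filtration $f$ in $\mathscr M$ of a point $z\in\varphi^{-1}(\mathscr R^{\rm ss})$ has $\operatorname{wt}(f)\le0$. Equality holds if and only if its limit lies in $\varphi^{-1}(\mathscr R^{\rm ss})$.*

*Proof.* By (F1) and (F2), there is a filtration $f'$ of $z$ in $\mathscr M^{\rm rel}$ with the same image in $\mathscr A$ as $f$. It has $\operatorname{wt}(f')\le0$. Apply Corollary 3.2.2 to $(f',f)$ and the multiplication map $\Theta^2\to\Theta\to\mathscr A$.

Let $\omega_1$ be the linear function that agrees with $\omega$ near the ray $(1,0)$. The toric divisor of this ray, with the cocharacter $(-1,1)$, is a relative filtration of $f'(0)$. So $\omega_1(-1,1)\le0$. By concavity,
$$\operatorname{wt}(f)\le\omega_1(0,1)=\operatorname{wt}(f')+\omega_1(-1,1)\le0.$$

If $\operatorname{wt}(f)=0$, then $\mathcal W=\Theta^2$ and both terms on the right vanish. By (F3), $f'(0)$ lies in $\varphi^{-1}(\mathscr R^{\rm ss})$, and the closed point of $\Theta^2$ maps to $\mathscr M^{\rm rel}$. These two points have the same image in $\mathscr R$. By openness, all of $\Theta^2$ maps to $\varphi^{-1}(\mathscr R^{\rm ss})$.

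Conversely, if the limit lies in this locus, apply the inequality to its cocharacter and to the inverse cocharacter. ∎

*Proof of Theorem 1.0.2.* Place the strata of Proposition 3.3.2 above the finitely many strata of Lemma 3.4.3. This gives a well-ordered $\Theta$-stratification with open stratum $\varphi^{-1}(\mathscr R^{\rm ss})$. The canonical filtrations of all other strata have positive weight. So the open stratum equals $\mathscr M^{\rm ss}(p)$ by Lemma 3.5.1. Its good moduli space is that of $\mathscr R^{\rm ss}$, which is proper over $X/\!\!/G$ by Proposition 3.4.2. ∎

## 4 Quasi-maps

In this section we prove Theorems 1.0.3 and 1.0.4. Until Section 4.4 we fix an admissible character $\theta$ and a degree $d<m$. *Sufficiently divisible* means that $\theta$ is divisible by $r$, and that the semi-invariants of weight $\theta$ have no common zero on $X^{\rm ss}:=X^{\theta\text{-ss}}$.

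A point of $Q_d(\theta)$ is a representable map to $X/G$ from a twisted semistable curve. It sends all nodes, markings and generic points to $X^{\rm ss}/G$, and $E(\theta)$ has positive degree on every unstable component.

### 4.1 Large parameters

Let $\mathscr M^{\rm gen}_d\subset\mathscr M$ be the locus where $\deg E(\theta)=d$ and every $\eta_v$ maps to $X^{\rm ss}/G$.

**Lemma 4.1.1.** *For $\delta\gg0$, the degree $d$ part of $\mathscr M^{\rm rel}$ for the character $\delta\theta$ is $\mathscr M^{\rm gen}_d$. It has no non-trivial relative graded points.*

*Proof.* If a point of $X^{\rm ss}$ lies in $V^{\ge0}$ for a non-zero cocharacter $\lambda$, then $\theta(\lambda)>0$ by the Hilbert–Mumford criterion. Finitely many cones occur, so $\theta(\lambda)\ge c|\lambda|$ for a uniform $c>0$. On $\mathscr M^{\rm gen}_d$ this gives $c\sum|\beta_v|\le d$, so this locus is bounded. The first term of (1) is then at most a constant times $\|\lambda\|$. For $\delta\gg0$, every non-trivial relative filtration therefore has negative weight.

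Conversely, consider a point of $\mathscr M^{\rm rel}$ of degree $d$. Lemma 3.3.1 gives $\mathsf b=O(\sqrt\delta)$. By [Ke, He], $X\setminus X^{\rm ss}$ is a finite union of invariant locally closed sets $S$ with the following structure. Each carries an equivariant flag $\lambda$ of subbundles of the trivial bundle $k^N$, with constant integer weights, such that every point lies in $V^{\ge0}$ and $\theta(\lambda)<0$.

Each member of the flag extends to an equivariant coherent subsheaf on the affine scheme $\overline S$. By reductivity there are a representation $U$ and an equivariant morphism $V\to\operatorname{Hom}(U,k^N)$ whose value at each point of $S$ has that member as its image.

Suppose that $u(\eta_v)\in S/G$. The corresponding subbundle of $E_v$ is the saturation of the image of a map $U(E_v)\to E_v$. The slopes of $U(E_v)$ are $O(\mathsf b)$, so this subbundle has degree at least $-O(\sqrt\delta)$. Use the flag $\lambda$ on $v$ and the trivial filtration elsewhere. By (1) and (2), its weight is at least $\delta-O(\sqrt\delta)$. For $\delta\gg0$ this contradicts relative semistability. ∎

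**Lemma 4.1.2.**

1. *If the torsion element of the torus given by $a\in\mathbb Q^N$ fixes a point of $X^{\rm ss}$, then $a$ is a vertex of $\Sigma$ with label $0$.*
2. *If a Gieseker map sends both ends of the chain over a node of $C$ to $X^{\rm ss}/G$, then only $s_0$ vanishes at that node, and the whole chain maps to $X^{\rm ss}/G$.*

*Proof.* The weights in the support of a point with finite stabilizer span $\mathbb Q^N$. In (1) they are integral on $a$, so $a$ is a $0$-cell of the arrangement.

For (2), use the notation of Lemma 2.2.2(2), and put $\lambda=a_{j_0}-a_j$ for $j\in J$. By that lemma, the value of $u$ at one end lies in $V^{\ge0}$ for $\lambda$, and its value at the other end lies in $V^{\ge0}$ for $-\lambda$. As $\theta(\lambda)$ and $\theta(-\lambda)$ cannot both be positive, $J=\{j_0\}$. The weights in the support of the first value are integral on $a_{j_0}$, so $j_0=0$ by (1).

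The chain is now one component, on which $E(\theta)$ has degree $0$. A semi-invariant that is non-zero at one end therefore vanishes nowhere on it. ∎

### 4.2 The weight formula

Define
$$\mathcal N_0:=\mathcal O\Big(\sum\sum_{j=1}^m\big(j-\tfrac12\big)\operatorname{div}\tau_j\Big).$$
Here and below, the outer sum is over the nodes and markings of the stable curve.

**Definition 4.2.1.** An assignment of degrees to the components of $C$ is *balanced* if the following holds whenever $t_j=0$. The subchain between the two nodes of index $j$, or the tail beyond the node of index $j$, has total degree $j$.

Let $Q'\subset\mathscr M^{\rm gen}_d$ be the open substack where all nodes and markings of $\widetilde C$ map to $X^{\rm ss}/G$ and the degrees of $E(\theta)$ are balanced.

**Proposition 4.2.2.** *For $\delta\gg0$, we have $Q'_d(\theta)=Q'$.*

*Proof.* **Step 1.** Let $z\in\mathscr M^{\rm gen}_d$, and let $h$ be a general semi-invariant of weight $\theta$. The zeros of $h(u)$ on the normalizations of the components of $C$ give an effective cycle $D$ on $C$. It has degree $d$ by Lemma 2.2.2(2).

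Fix a node or marking of the stable curve. A point of $C$ above it has homogeneous coordinates $(x:y:\tau_j)$, with $y$ omitted at a marking. Let $n'_j$ be the degree of the part of $D$ where the last coordinate is non-zero. Let $n_j$ be the degree of the part where it is the only non-zero coordinate. These numbers do not depend on the general $h$. If $t_j=0$ and $j<m$, the charts of Section 2.1 give
$$n_{j+1}=n'_j+(\text{multiplicity of }D\text{ at the nodes of index }j).\tag{3}$$

A filtration in $\mathscr A$ is given by the weights $\xi_j$ of the $\tau_j$, for $1\le j\le m$. Put $\xi_{m+1}=0$, and put $\xi_0=0$ at a node. The only constraints are $\xi_j\ge\xi_{j+1}$ whenever $t_j\ne0$. By (F1), (F2) and Lemma 4.1.1, every such $\xi$ lifts to a filtration $f$ of $z$ in $\mathscr M^{\rm gen}_d$.

**Step 2.** We claim that the weight of $\langle E(\theta),\mathcal H\rangle\otimes\mathcal N_0$ on any such $f$ is
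$$\Psi(\xi)=\sum\sum_{j=1}^m\Big[\big(n_j-j+\tfrac12\big)\max(\xi_j,0)+\big(n'_j-j+\tfrac12\big)\min(\xi_j,0)\Big].$$

Extend $f$ to a family over $\mathbb P^1$ that is trivial near $\infty$. The weight of the Deligne pairing is minus the intersection number $E(\theta)\cdot\pi^*\mathcal H$ on the total space. Choose $h$ to be non-zero also at the generic points of the central fiber of $C$. The vertical zeros of $h(u)$ are then contracted by $\pi$, and $E(\theta)$ has degree $0$ on the contracted chains. So $\pi_*c_1(E(\theta))$ is represented by the closure of the orbit of $D$. The weight is therefore the sum of the weights of $\mathcal H$ along the orbit closures of the points of $D$.

The bundle $\omega^{\log}$ contributes $0$. The bundle $I_j\mathcal O_C$ is generated by $x,y,\tau_j$, which have weights $0,0,\xi_j$. Its weight along an orbit is the least weight of a non-zero coordinate. So it contributes $n_j\xi_j+(n'_j-n_j)\min(\xi_j,0)$. Finally, $\mathcal N_0$ contributes $-(j-\frac12)\xi_j$. This proves the claim.

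**Step 3.** Suppose $z\in Q'$. Then $n_j\le j-1$ for every $j$. If $\tau_j=0$ at $z$, then $n'_j\ge j$, and otherwise $\xi_j\ge0$. Hence $\Psi(\xi)\le-\frac12\sum\sum|\xi_j|$.

Conversely, suppose that $\Psi(\pm e_j)\le0$ for every signed basis vector satisfying the constraints. Let $t_j=0$. If $j\ge1$, then $-e_j$ is allowed, so $n'_j\ge j$. This inequality is trivial for $j=0$. As $d<m$, it forces $j<m$. Then $e_{j+1}$ is allowed, so $n_{j+1}\le j$. By (3), the cycle $D$ misses the nodes of index $j$, and $n'_j=j$.

At a marking $e_1$ is always allowed, so $n_1=0$ and $D$ misses the marking. Lemma 4.1.2(2) now shows that $z\in Q'$. So every point outside $Q'$ has a filtration with $\xi=\pm e_j$ and $\Psi(\xi)\ge\frac12$.

**Step 4.** The stack $\mathscr M^{\rm gen}_d$ is of finite type and independent of $\delta$, and the norm from $\mathscr A$ is positive definite on it. By (F4), the weight of $\det R\Gamma(E)$ is $O(|\xi|)$. Thus $\operatorname{wt}_0(f)=\delta\Psi(\xi)+O(|\xi|)$. Semistability of a point of $\mathscr M^{\rm rel}$ is tested by filtrations in $\mathscr M^{\rm rel}$, so Step 3 completes the proof. ∎

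### 4.3 The proof of Theorem 1.0.3

Let $\mathfrak W$ be the smooth stack of twisted semistable curves with untwisted markings and nodes of order dividing $r$, equipped with non-negative integer degrees on the components. We require the degrees to sum to $d$ and to be positive on unstable components. There is a forgetful map $Q_d(\theta)\to\mathfrak W$.

Let $\mathfrak K$ parameterize the following data:

- a point of $\mathscr A$;
- a balanced assignment of non-negative integer degrees, with sum $d$;
- a divisor $\rho$ of $r$ for each node of the curve $\overline C$ obtained by contracting the unstable components of degree $0$.

This stack is étale over $\mathscr A$, hence smooth. We identify $\mathscr A$ with the open substack of $\mathscr E$ where $s_j\ne0$ for all $j>0$. Then $\widetilde C$ is defined over $\mathfrak K$ and has smooth total space.

A node of $\overline C$ has equation $xy=(\prod t)^{2r}$, where the product is over the nodes of $C$ above it. Replace it by $\{\xi\eta=(\prod t)^{2r/\rho}\}/\mu_\rho$. This gives a twisted curve $\mathcal C$, and so a morphism $\kappa:\mathfrak K\to\mathfrak W$.

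On $\widetilde C$ the divisors of $x$ and $y$ are divisible by $r$. Their $\rho$-th roots define a contraction $q:\widetilde C\to\mathcal C$. It is proper and birational, and $\mathcal C$ has toric singularities, so $Rq_*\mathcal O=\mathcal O$. By flatness this persists after any base change.

**Lemma 4.3.1.** *The morphism $\kappa:\mathfrak K\to\mathfrak W$ is proper and birational, with finite relative inertia.*

*Proof.* It is of finite type, and it is an isomorphism over the locus of smooth curves, which is dense in both stacks. So the valuative criteria for $\kappa$ and for its separated diagonal may be checked on $R$-points of $\mathfrak W$ with smooth generic fiber.

Each node of the stable model corresponds to an interval, whose length is the order of its smoothing parameter. Each marking corresponds to a ray. The unstable components are points on these intervals and rays. On each, list their distances to the nearest endpoint, repeated according to degree, as $z_1\ge z_2\ge\cdots$. Continue the list by zeros.

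A lift to $\mathscr A$ is determined, up to unique isomorphism, by the numbers $\operatorname{ord}\tau_j$. At a node, $\operatorname{ord}\tau_0$ is half the length of the interval. The components of the expansion lie at distances $\operatorname{ord}\tau_j$ from the endpoints. It dominates the given curve with balanced degrees exactly when $\operatorname{ord}\tau_j=z_j$ for $1\le j\le m$. So a lift exists after a ramified extension, and it is unique. The integers $\rho$ must be the orders of the given nodes, and these orders determine the twisted structure because the generic fiber is smooth. ∎

*Proof of Theorem 1.0.3.* Since $Rq_*\mathcal O=\mathcal O$, pullback along $q$ is fully faithful on bundles and sections, and it preserves tangent complexes. So it defines an open immersion of derived mapping stacks over $\mathfrak K$. By Lemma 4.1.2(1), the nodes of a stable quasi-map have order dividing $r$, and its pullback is Gieseker. We obtain a representable étale morphism
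$$Q_d(\theta)\times_{\mathfrak W}\mathfrak K\to Q'.$$
We show that each geometric fiber is a single point.

Fix a point of $Q'$, and let $R\subset\widetilde C$ be a maximal chain of unstable components of degree $0$. Some semi-invariant vanishes nowhere on $R$. So $R$ maps to a residual gerbe $B\Gamma$ of $X^{\rm ss}/G$. The fundamental group of $R$ is $\mu_r$, and its image in $\Gamma$ is $\mu_\rho$ for some $\rho\mid r$. Assign this $\rho$ to the node under $R$.

Then $E|_R$ is pulled back along $q$ from $B\mu_\rho$, and this identification extends along the two adjacent branches. So $E$ descends to $\mathcal C$, and hence so does $u$. The descended map is representable for this choice of $\rho$ and for no other, and it is a stable quasi-map. Thus $Q'\cong Q_d(\theta)\times_{\mathfrak W}\mathfrak K$, compatibly with derived structures.

The first assertion now follows from Proposition 4.2.2 and Lemma 4.3.1. Both $\mathfrak K$ and $\mathfrak W$ are smooth, and quotient singularities are rational, so $R\kappa_*\mathcal O_{\mathfrak K}=\mathcal O_{\mathfrak W}$. Derived base change gives the identity for $\mathcal O^{\rm vir}$. The identity for cycles is Costello's pushforward formula [HW] for the proper morphism $\kappa$ of degree $1$. ∎

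### 4.4 The proof of Theorem 1.0.4

We use virtual non-abelian localization ([HL2]; see also [KM, Thm. 5.6]). Let $\mathscr Z$ be a quasi-smooth stack of finite type with a proper good moduli space, stratified by a line bundle and a norm. For a perfect complex $\mathcal F$, it states that
$$\chi^{\rm vir}(\mathscr Z,\mathcal F)=\chi^{\rm vir}(\mathscr Z^{\rm ss},\mathcal F)+\sum_Z\chi^{\rm vir}\big(Z,\mathcal F\otimes e(N_Z)^{-1}\big),\tag{4}$$
where $Z$ runs over the centers of the unstable strata. Here
$$e(N_Z)^{-1}=\operatorname{Sym}\big(\mathbb L^-\oplus(\mathbb L^+)^\vee\big)\otimes\det(\mathbb L^+)^\vee[-\operatorname{rk}\mathbb L^+],$$
and $\mathbb L^\pm$ are the parts of $\mathbb L_{\mathscr Z}|_Z$ of positive and negative weight, in the convention of [HL2].

*Proof of Theorem 1.0.4.* Let $p_\pm$ be parameters given by Theorem 1.0.3. Put $p_\nu=p_-+\nu(p_+-p_-)$ for $\nu\in\mathbb Q_\epsilon$ with $0\le\nu\le1$. Then $L_{p_\nu}=L_{p_-}\otimes\mathcal K^\nu$ for a rational line bundle $\mathcal K$.

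The bounds in Proposition 3.3.2 are uniform in $\nu$. So all the loci $\mathscr M^{\rm rel}$ lie in one quasi-compact open substack $\mathscr U$. For the same reason there is a quasi-compact open $\mathscr U'\supset\mathscr U$ such that, for every $\nu$, each unstable point of $\mathscr U$ is destabilized by a filtration in $\mathscr U'$.

Apply (F4) to $\mathscr U'$. Semistability in $\mathscr U$ is then decided by the signs of finitely many functions $c+\nu c'$, with $c\in\mathbb Q_\epsilon$ and $c'\in\mathbb Q$. The isolated zeros $\nu_i$ of these functions are the walls, and $\mathscr M^{\rm ss}(p_\nu)$ is constant between consecutive walls.

A point is semistable just to the right of $\nu_i$ if and only if it is $p_{\nu_i}$-semistable and all its filtrations of $L_{p_{\nu_i}}$-weight $0$ have $\mathcal K$-weight $\le0$. By Lemma 3.5.1, these are exactly its filtrations within $\mathscr M^{\rm ss}(p_{\nu_i})$. So the semistable loci on the two sides of the wall are the $\mathcal K^{\pm1}$-semistable loci of $\mathscr M^{\rm ss}(p_{\nu_i})$. At $\nu=0$ and $\nu=1$ this stack is Deligne–Mumford, so nothing changes there.

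By Theorem 1.0.2, $\mathscr M^{\rm ss}(p_{\nu_i})$ has a proper good moduli space. So Theorem 3.1.1, applied to $\mathcal K^{\pm1}$ and the norm from the proof of Lemma 3.4.3, gives the two stratifications. Subtract the two instances of (4) and sum over $i$. The left side telescopes to $\chi^{\rm vir}(Q'_+,\mathcal F)-\chi^{\rm vir}(Q'_-,\mathcal F)$. Theorem 1.0.3 and the projection formula complete the proof. ∎
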